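# Sources of Simple Modules, Deligne–Lusztig Varieties, and a Proof of Feit's Finiteness Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Feit's conjecture that a finite $p$-group has only finitely many modules which are sources of simple modules of finite groups. We also show, for every odd prime, that the vertex of a simple module does not bound the defect of its block. This answers a question of Puig.

**MR Subject Classification:** 20C20, 20C33

## 1 Introduction and Results

**1.1.** Let $k$ be an algebraically closed field of characteristic $p>0$. Feit [Fe] conjectured that the simple modules with a given vertex, taken over all finite groups, have only finitely many sources. Dade [Da] proved that only finitely many of these sources have any given dimension. Puig settled the cases of $p$-soluble and of symmetric groups. Danz and Müller [DM] added the alternating groups, the double covers, and the Weyl groups of types $B$ and $D$.

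Further cases come from Puig's conjecture on source algebras, whose known instances are listed in [KLTY]. A proof of Donovan's conjecture has been announced in [OA]. It concerns Morita equivalence classes of blocks, which do not determine sources.

Using the classification of finite simple groups, we prove Feit's conjecture in full.

**Theorem A.** *Let $Q$ be a finite $p$-group. As $G$ runs through all finite groups containing $Q$, only finitely many isomorphism classes of $kQ$-modules occur as sources of simple $kG$-modules with vertex $Q$.*

**1.2.** The method of [DM] is to bound the defect of a block in terms of a vertex of a simple module, and then to apply Puig's conjecture. No such bound exists for $p=2$. Puig asked whether one exists for odd $p$; see [Zh] and [DM, 3.4]. It does not.

**Theorem B.** *Let $p$ be odd, and let $q$ be a prime power with $(q-1)_p=p^a>1$. The principal block of $k\mathrm{PGL}_p(q)$, whose defect groups have order $p^{a(p-1)+1}$, contains a simple module with vertex $C_p\times C_p$.*

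We therefore bound the dimensions of sources directly, and we make no claim about Puig's conjecture. The main new result is Theorem 4.2, on groups of Lie type of bounded rank. Its proof compares a variety with its fixed points under the vertex, which need not normalise any Borel subgroup.

Several other steps build on earlier ideas.

- The Clifford theory follows Puig's treatment of $p$-soluble groups.
- Part (b) of Theorem 3.1 is a question studied by Salminen [Sa] and Kessar [Ke].
- Estimates close to Proposition 4.3(a) were obtained by Eteve [Et] and in [OA]. Our proof uses instead the boundary argument of Bonnafé and Rouquier [BR1], and does not depend on those preprints.
- Section 5 rests on [BDR]; compare Ruhstorfer's equivariant Jordan decomposition [Ru].
- The abacus moves in Section 6 go back to Scopes [Sc], Jost [Jo], and Hiss and Kessar [HK].

**1.3.** Section 2 sets up the language. Section 3 reduces Theorem A to quasi-simple groups and handles those not of Lie type in characteristic $\ne p$. The remaining groups occupy Sections 4–6. Theorem B is proved in Section 7.

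Simple modules and their sources are defined over $\overline{\mathbb F}_p$, so we take $k=\overline{\mathbb F}_p$. We let $\mathcal O$ be a sufficiently large complete discrete valuation ring of characteristic $0$ with residue field $k$. All bounds may depend on $p$. We write $U\mid V$ if $U$ is isomorphic to a direct summand of $V$.

## 2 Caps and Complexes of $p$-Permutation Modules

Throughout, $Q$ is a finite $p$-group.

**2.1.** *Caps.* (a) A *cap* of a $kQ$-module is an indecomposable summand with vertex $Q$. A cap of $V\otimes W$ is a summand of $V_0\otimes W_0$, for caps $V_0$ of $V$ and $W_0$ of $W$. The caps of an inflated module are the inflations of the caps. A cap of a tensor induced module $\mathrm{Ten}_R^QV$ is a summand of $\mathrm{Ten}_R^QV_0$ for a cap $V_0$ of $V$, since all other terms are induced from proper subgroups of $Q$.

(b) A $kQ$-module is *torsion* if each of its caps is an endo-permutation module of finite order in the Dade group $D(Q)$. We use the following facts, for which see [Th]:

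- $D(Q)$ is finitely generated, and it is finite if $Q$ is cyclic.
- Inflation and tensor induction give homomorphisms of Dade groups.
- The relative syzygies, which are defined over $\mathbb F_p$, generate a subgroup of finite index.

Thus torsion $kQ$-modules have only finitely many caps altogether. They are closed under duals, tensor products, inflation and tensor induction.

(c) A projective representation of $Q$ lifts uniquely to a linear one. Suppose that $Q$ acts on a group $N$, and that $X$ is an irreducible projective representation of $N$ which is $Q$-stable, meaning that $Q$ acts compatibly on $\mathrm{End}_k(X)$. We write $X_Q$ for the resulting $kQ$-module. If $X$ is a $kN$-module, this extends it to $N\rtimes Q$. Vertices and sources of projective representations are defined through central $p'$-extensions.

**Lemma 2.2.** *If $N$ is abelian in 2.1(c), then $p\nmid\dim X$ and $X_Q$ is torsion.*

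*Proof.* Let $A$ be the quotient of $N$ by the elements acting as scalars. Commutators give a non-degenerate $Q$-invariant alternating pairing $A\times A\to k^\times$. Hence $A$ is a $p'$-group, and $\mathrm{End}_k(X)$ is a direct sum of lines indexed by $A$. These lines are permuted by $Q$, so $X_Q$ is endo-permutation.

By the four squares theorem there is an integer $4\times4$ matrix $J$ with $J^{\mathsf T}J=(|A|-1)I$. Then $\{(a,Ja):a\in A^4\}$ is a $Q$-stable Lagrangian subgroup of $A^8$. Its eigenspaces on $X^{\otimes8}$ are lines permuted by $Q$. So $X_Q^{\otimes8}$ is a permutation module. ∎

**Lemma 2.3.** *Let $Q$ act on $G$, and let $N\unlhd G$ be $Q$-stable with $G/N$ abelian.*

(a) *Let $M$ be a $Q$-stable simple $kG$-module. Each cap of $M_Q$ is a summand of $E\otimes X_Q$, with $E$ torsion and $X$ a $Q$-stable simple constituent of $M|_N$.*

(b) *Let $X$ be a $Q$-stable simple $kN$-module. There is a $Q$-stable simple $kG$-module $M$ over $X$, and $X_Q\mid E\otimes M_Q$ with $E$ torsion.*

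*Proof.* A cap of $M_Q$ comes from a $Q$-stable homogeneous component of $M|_N$. This component is $X\otimes Y$, where $Y$ is an irreducible projective representation of a subgroup of $G/N$. Lemma 2.2 gives (a).

The simple modules over $X$ form one orbit under the $p'$-group $\mathrm{Hom}(G/N,k^\times)$, so one of them is $Q$-stable. Since $p\nmid\dim Y$, we have $X_Q\mid X_Q\otimes Y_Q\otimes Y_Q^*\mid M_Q\otimes Y_Q^*$. ∎

**2.4.** *Complexes.* Let $U$ be an indecomposable $p$-permutation $k\Gamma$-module, and let $U(R)$ be its Brauer quotient at a $p$-subgroup $R$, a module for $N_\Gamma(R)/R$. It is non-zero precisely when $R$ lies in a vertex. If $R$ is a vertex, then $U(R)$ is indecomposable projective and determines $U$. Otherwise it has no projective summand. The Brauer functor detects isomorphisms between modules with vertex $R$; see [Br1].

A bounded complex $\Pi$ of $p$-permutation modules is *minimal* if it has no non-zero contractible summand. In that case no $\Pi(R)$ has a non-zero contractible summand with projective terms. Let $j$ be the first or last degree with $\Pi^j\ne0$, and let $R$ be a vertex of a summand of $\Pi^j$. Then $H^j(\Pi(R))\neq0$. This gives the following fact, due to Bouc:

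$(*)$ If all $\Pi(R)$ have their cohomology in degrees $[a,b]$, then the minimal complex $\Pi$ lives in degrees $[a,b]$.

Let $\Gamma$ act on a quasi-projective variety $Y$ in characteristic $\ne p$. By Rickard [Ri], $\mathrm R\Gamma_c(Y,k)$ is represented by a minimal complex $\Pi_Y$ of $p$-permutation modules such that $\Pi_Y(R)$ is homotopy equivalent to $\Pi_{Y^R}$ for all $R$. Thus $\Pi_Y$ lives in degrees $[0,2\dim Y]$, and the vertices of its summands have fixed points on $Y$.

**2.5.** *A numerical invariant.* For $kG$-modules put $[U:M]=\dim\mathrm{Hom}_G(U,M)$. For a complex put
$$[\Pi:M]=\sum_j[\Pi^j:M],\qquad h(\Pi,M)=\dim H^*\mathrm{Hom}_G(\Pi,M).$$
If $Q$ acts on $G$, define
$$m(Q,M)=\sum_U[U:M],\qquad m(Q,G)=\max_{S\text{ simple}}m(Q,S).$$
Here $U$ runs through the indecomposable $p$-permutation $k[G\rtimes Q]$-modules with vertex $Q$. These are projective over $G$, so $m(Q,-)$ is additive on exact sequences.

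(a) If $M$ is a $k[G\rtimes Q]$-module, then the caps of $M|_Q$ have dimension at most $m(Q,M)$. Indeed, $M|_Q=\mathrm{Hom}_G(k[(G\rtimes Q)/Q],M)$, and summands of the permutation module with smaller vertex contribute no caps.

(b) Let $G\unlhd\Gamma$ have $p$-power index, let $R\le\Gamma$ satisfy $R\cap G=1$, and let $M$ be a simple $k\Gamma$-module. Summing over the indecomposable $p$-permutation $k\Gamma$-modules with vertex $R$, we have $\sum_U[U:M]\le|\Gamma:G|^2\,m(R,G)$.

(c) If $G_0\unlhd G$ is $Q$-stable of $p$-power index, then $m(Q,G)\le|G:G_0|\,m(Q,G_0)$.

Both (b) and (c) follow from Green's indecomposability theorem, because the modules $U$ are induced from $GR$ and $G_0Q$, respectively.

**Lemma 2.6.** *Let $G\unlhd\Gamma$ with $P=\Gamma/G$ a $p$-group, and let $M$ be a simple $k\Gamma$-module. Let $\Pi$ be a complex of $k\Gamma$-modules that are projective over $G$, living in $n$ consecutive degrees. Assume that it has no non-zero contractible summand with projective terms. Write $\Pi^j=A^j\oplus B^j$, where $A^j$ is projective and $B^j$ has no projective summand, and fix $j_0$. Then $[\Pi:M]$ is bounded in terms of $|P|$, $n$, $h(\Pi,M)$ and $\sum_{j\ne j_0}[B^j:M]$.*

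*Proof.* Consider the complex of $kP$-modules with terms $D_j=\mathrm{Hom}_G(\Pi^j,M)$, and let $\nu=\sum_{x\in P}x$. Then $\nu D_j$ consists of the $k\Gamma$-maps $\Pi^j\to M$ that factor through a projective module. As $M$ is simple, a non-zero map of this kind forces a projective summand of its domain (compare [Li]). Hence $\nu D_j=\mathrm{Hom}_\Gamma(A^j,M)$. Writing $a_j=\dim\nu D_j$, we get
$$\dim D_j=|P|\,a_j+[B^j:M].$$

The maps in $\nu D_j$ vanish on the image of $B^{j-1}$ for the same reason. They vanish on the image of $A^{j-1}$ because $A^{j-1}\to A^j$ is a radical map. So $\nu$ annihilates the differential of $D$, and maps $D_j$ modulo boundaries into the cycles. With $h=h(\Pi,M)$, this gives
$$a_j\le h+\dim D_{j-1}\qquad\text{and}\qquad a_j\le h+\dim D_{j+1}.$$
Working inwards from both ends bounds $\dim D_j$ for $j\ne j_0$. Finally, $\dim D_{j_0}\le h+\dim D_{j_0-1}+\dim D_{j_0+1}$. ∎

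## 3 Reducing Feit's Conjecture to Quasi-Simple Groups

For a simple $kK$-module $X$ with vertex $R$, put $v(X)=|R:O_p(Z(K))|$. The proof of the next theorem is completed in Section 6.

**Theorem 3.1.** *There is a function $f\ge1$ with the following property. Let $K$ be quasi-simple, or let $K=\mathbf K^F$ with $\mathbf K$ simple and simply connected in characteristic $\ne p$. Let $Q$ act on $K$, and let $X$ be a $Q$-stable simple $kK$-module.*

(a) *If $|Q|\le c$ and $v(X)\le c$, then the caps of $X_Q$ have dimension at most $f(c)$.*

(b) *If $v(X)=1$, then $X_Q$ is torsion.*

**Remark 3.2.** Let $X=X_1\boxtimes\dots\boxtimes X_n$ be a $Q$-stable simple module for a direct product whose factors are permuted by $Q$. Suppose that Theorem 3.1 holds for the $X_i$. We have $v(X)=\prod v(X_i)$ and $X_Q=\bigotimes\mathrm{Ten}_{Q_i}^Q(X_i)_{Q_i}$, over orbit representatives $i$ with stabilisers $Q_i$. At most $\log_pv(X)$ indices have $v(X_i)>1$. So if $|Q|,v(X)\le c$, then each cap of $X_Q$ is a summand of $E\otimes W$, with $E$ torsion and $\dim W\le f(c)^{\log_pv(X)}$.

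*Proof of Theorem A.* Let $M$ be an irreducible projective representation of $G$ with vertex $Q$, where $|Q|\le c$. We show by induction on $|G|$ that each source of $M$ is a summand of $E\otimes W$, with $E$ torsion and $\dim W\le f(c)^{\log_p|Q|}$. By 2.1 this bounds the dimension of the source, and Dade's theorem completes the proof.

We may assume that $G\ne1$ and that $M$ is not induced from a proper subgroup. Let $N$ be a minimal normal subgroup. By Clifford theory $M=X\otimes Y$, where $X$ is irreducible on $N$ and $Y$ is an irreducible projective representation of $G/N$.

For $N\le H\le G$ we have $\mathrm{End}_k(M)^H=1\otimes\mathrm{End}_k(Y)^H$. So $QN/N$ is a vertex of $Y$, by Higman's criterion. By the Mackey formula, a vertex of $X|_N$ has order at most $|Q\cap N|$.

A source of $M$ is a cap of $X_Q\otimes Y_Q$, and the caps of $Y_Q$ are inflated from sources of $Y$. Apply the inductive hypothesis to $Y$. Apply Lemma 2.2 to $X$ if $N$ is abelian, and Remark 3.2 otherwise. The claim follows since $|Q|=|Q\cap N|\,|QN/N|$. ∎

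**Lemma 3.3.** *Let $K$, $Q$, $X$ be as in Theorem 3.1.*

(a) *The defect groups of the block of $K/O_p(Z(K))$ containing $X$ have $p$-rank bounded in terms of $v(X)$.*

(b) *Let $v(X)=1$. Then $X_Q$ is torsion if $Q$ has cyclic image in $\mathrm{Out}(K)$, or if $X^*$ is isomorphic to $X$ or to a Galois conjugate of $X$.*

*Proof.* (a) By Knörr [Kn], we can choose a vertex $R$ and a defect group $D$ with $C_D(R)\le R\le D$. Let $A$ be a maximal abelian normal subgroup of $D$. As $\Omega_1(A)$ has at most $|R|$ points fixed by $R$, its rank is at most $|R|\log_p|R|$. Now $D/A$ embeds in $\mathrm{Aut}(A)$, whose $p$-subgroups have rank bounded in terms of the rank of $A$ [Kh, Ch. 2].

(b) Since $\mathrm{End}_k(X)$ is a block of $k[K/O_p(Z(K))]$, the module $X_Q$ is endo-permutation. We may assume that $Q$ acts faithfully and that $X_Q$ has a cap $V$. Then $X$ has a cap on $Q\cap\mathrm{Inn}(K)$, and is free on this subgroup. So $Q$ embeds in $\mathrm{Out}(K)$, which settles the cyclic case. In the other case $V^*$ is Galois conjugate to $V$. Galois conjugation fixes a subgroup of finite index in $D(Q)$, so $V$ has finite order. ∎

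**3.4.** *First cases of Theorem 3.1.* We may assume that $Z(K)$ is a $p'$-group acting faithfully on $X$. In part (a), finitely many groups can be ignored.

*Sporadic groups, the Tits group and exceptional covers.* Only (b) needs proof. By [GLS, §§2.5, 6.1, 6.3], the Sylow $p$-subgroups of the outer automorphism group are cyclic, except when $p=2$ and $K/Z(K)$ is $\mathfrak A_6$ or $\mathrm{PSU}_4(3)$. For the triple covers of these two groups, the stabiliser of a faithful central character in the outer automorphism group has order $2$. So Lemma 3.3(b) applies.

*Alternating groups.* We regard $\mathfrak A_6$ as $\mathrm{PSL}_2(9)$. For the others, (b) again follows from Lemma 3.3(b). For (a), let $n\ge8$. If $Q$ acts by inner automorphisms, use [DM, Thm. 3.10] and the Mackey formula. Otherwise $p=2$, and $X$ extends to a simple $k\mathfrak S_n$-module. The block of this extension has bounded defect by [DM, Thm. 3.9(b)], so the same argument applies to $\mathfrak S_n$.

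*Lie type in characteristic $p$.* Either $X$ is the Steinberg module, or it lies in a block of full defect [Hu]. The Steinberg module is projective and self-dual, so Lemma 3.3(b) applies. In the other case $v(X)>1$, and Lemma 3.3(a) bounds $|K|$.

By the classification, it remains to treat $K=\mathbf K^F$ in characteristic $r\neq p$.

## 4 Groups of Lie Type of Bounded Rank

**4.1.** *Notation.* Let $\mathbf G$ be a connected reductive group over $\overline{\mathbb F}_r$, with Steinberg endomorphism $F$ and Weyl group $\mathcal W$. Put $G=\mathbf G^F$, and similarly for other $F$-stable groups. Let $\mathcal L(g)=g^{-1}F(g)$. In this section, *bounded* means bounded in terms of $\dim\mathbf G$ and $|Q|$.

**Theorem 4.2.** *If $Q$ acts on $\mathbf G$ by algebraic automorphisms commuting with $F$, then $m(Q,G)$ is bounded.*

Let $\mathbf w$ be a sequence of $l$ simple reflections with product $w$, where $l$ is at most the number of positive roots. Let $Y(\mathbf w)$ be its Deligne–Lusztig variety. We use the following facts, ignoring purely inseparable morphisms.

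**(D1)** $Y(\mathbf w)$ is smooth and quasi-affine of dimension $l$. The group $G$ acts with stabilisers of $r$-power order, and the finite torus $T_w$ acts freely. So $C_{\mathbf w}=\Pi_{Y(\mathbf w)}$ is a complex of projective $kG$-modules. Its Euler characteristic is $\sum_\theta R_{T_w}^G(\theta)$; see [DL, BR1].

**(D2)** $X(\mathbf w)=Y(\mathbf w)/T_w$ has a smooth compactification whose boundary is a strict normal crossings divisor with $G$-stable branches. The boundary strata are the $X(\mathbf v)$ for proper subsequences $\mathbf v$. In the normalisation $\overline Y$ of this compactification in $Y(\mathbf w)$, the preimage of $X(\mathbf v)$ is $Y(\mathbf v)/A_{\mathbf v}$ for some $A_{\mathbf v}\le T_v$ [BR2, Thm. 1.2].

**(D3)** Write $C_w$ for the complex of a reduced expression. Every indecomposable projective module occurs in some $C_w$. If it occurs in $C_w$ in a degree other than $\ell(w)$, then it occurs in some $C_v$ with $\ell(v)<\ell(w)$ [BR1, §8].

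**(D4)** Let $\mathbf{TU}$ be a Borel subgroup with $\mathbf T$ an $F$-stable maximal torus. Then $\mathcal L^{-1}(\mathbf U)$ is a $G\times T$-equivariant affine space bundle over some $Y(w)$, with $\ell(w)=\dim\mathbf U/(\mathbf U\cap F\mathbf U)$. Every $w$ arises in this way.

For a complex $C$ and a simple module $S$, put $h^j(C,S)=\dim\mathrm{Hom}_{D^b(kG)}(C,S[-j])$. If $C$ is a minimal complex of projectives, this is the multiplicity of the projective cover of $S$ in $C^j$.

For $A\le T_w$ we have $\mathrm R\Gamma_c(Y(\mathbf w)/A)=\mathrm R\Gamma_c(Y(\mathbf w))\otimes^{\mathbb L}_{kA}k$. As $A$ is abelian of bounded rank, $k$ has a projective resolution over $kA$ whose $i$-th term is a summand of a free module of rank bounded in terms of $i$ and $\dim\mathbf G$. Hence
$$h^j(\mathrm R\Gamma_c(Y(\mathbf w)/A),S)\le c_j\,h(C_{\mathbf w},S),\tag{1}$$
where $c_j$ depends only on $j$ and $\dim\mathbf G$.

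**Proposition 4.3.** *Let $S$ be a simple $kG$-module.*

(a) *The number $h(C_{\mathbf w},S)$ is bounded. So is the composition length of the reduction of any $\chi\in\mathrm{Irr}(G)$.*

(b) *Let $\mathbf{VL}$ be a parabolic subgroup with $F$-stable Levi complement $\mathbf L$. Let $\mathbf H$ be connected and $F$-stable with $[\mathbf L,\mathbf L]\le\mathbf H\le\mathbf L$, and put $Y=\mathcal L^{-1}(\mathbf{VH})$. Then $h(\Pi_Y,S)$ is bounded.*

*Proof.* (a) Put $Y=Y(\mathbf w)$, and consider the triangle
$$\mathrm R\Gamma_c(Y)\xrightarrow{\ \phi\ }\mathrm R\Gamma(Y)\longrightarrow\partial .$$
Embed $Y$ equivariantly as a dense open subset of an affine variety. Then $\phi$ factors through the cohomology of the extension by zero of $k$ to that variety. This is a perfect complex, and by Artin vanishing it is represented by projectives in degrees $\le l$. By Poincaré duality, $\phi$ also factors through a complex of projectives in degrees $\ge l$. So $\mathrm{Hom}(\phi,S[-j])=0$ for $j\ne l$, and therefore $h^j(C_{\mathbf w},S)\le h^{j-1}(\partial,S)$ for $j\neq l$.

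Let $u:Y\to\overline Y$ be the inclusion. The cover in (D2) is tame and abelian. By Abhyankar's lemma, on a stratum of codimension $c$ the sheaf $R^iu_*k$ is the $i$-th cohomology of the kernel of the local monodromy map. It is thus $G$-equivariantly constant of rank $\binom ci$. So $\partial$ is an iterated extension of at most $3^l$ complexes $\mathrm R\Gamma_c(Y(\mathbf v)/A_{\mathbf v})[-i]$ with $0\le i\le l$. By (1),
$$\sum_{j\ne l}h^j(C_{\mathbf w},S)\le c'\sum_{\mathbf v<\mathbf w}h(C_{\mathbf v},S)$$
with $c'$ bounded.

Put $b_\chi(\mathbf w)=\sum_Sd_{\chi S}\,h(C_{\mathbf w},S)$. This is the total multiplicity of $\chi$ in the terms of $C_{\mathbf w}$. At most $|\mathcal W|$ of the characters $R_{T_w}^G(\theta)$ contain $\chi$, and each has norm at most $|\mathcal W|$. The Euler characteristic therefore controls the middle degree, and
$$b_\chi(\mathbf w)\le|\mathcal W|^2+2c'\sum_{\mathbf v<\mathbf w}b_\chi(\mathbf v).$$
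By induction on $l$, all $b_\chi(\mathbf w)$ are bounded. Every $S$ has some $d_{\chi S}\ne0$, which gives the first claim. The second follows from (D3).

(b) Choose an $F$-stable Borel subgroup $\mathbf{TU}_L$ of $\mathbf L$, with $\mathbf T$ an $F$-stable maximal torus. Put $\mathbf B=(\mathbf T\cap\mathbf H)\mathbf U_L$ and $\mathbf U=\mathbf{VU}_L$. The Bruhat decomposition of $\mathbf H$ stratifies $Y$ into boundedly many pieces $Y_x=\mathcal L^{-1}(\mathbf{VB}x\mathbf B)$, with $x\in N_{\mathbf H}(\mathbf T)$.

Let $Z_x=\mathcal L^{-1}(\mathbf Ux)$. By Lang's theorem, multiplication $Z_x\times\mathbf B\to Y_x$ is surjective. Its fibres are the orbits of $\{b\in\mathbf B:b^{-1}\mathbf UxF(b)=\mathbf Ux\}$. This group is the semidirect product of a connected unipotent group with $A=(\mathbf T\cap\mathbf H)^{xF}$. So, up to a bounded shift,
$$\mathrm R\Gamma_c(Y_x)\cong\mathrm R\Gamma_c(Z_x)\otimes^{\mathbb L}_{kA}\mathrm R\Gamma_c(\mathbf B).$$
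Here $H_c^*(\mathbf B)$ has bounded dimension and trivial $A$-action.

If $\mathcal L(y)=x$, then right multiplication by $y^{-1}$ identifies $Z_x$ with $\mathcal L^{-1}({}^y\mathbf U)$, and $A$ with a subgroup of $({}^y\mathbf T)^F$. Now (D4), (1) and (a) bound $h^j(\Pi_Y,S)$ for $0\le j\le2\dim Y$. ∎

**4.4.** *Fixed points.* Let $R$ be a $p$-group of automorphisms of $\mathbf G$. Then $\mathbf G^R$ is reductive. If $R$ normalises $\mathbf{VL}$ and $\mathbf L$, then $\mathbf V^R$ is connected and $\mathbf V^R(\mathbf L^R)^\circ$ is a parabolic subgroup of $(\mathbf G^R)^\circ$ [BDR, §3.A].

Moreover, the component group of $\mathbf G^R$ is a $p$-group of order bounded in terms of $|R|$ and $\dim\mathbf G$. By induction it suffices to check this for $|R|=p$. Lift $R$ to the cover $Z(\mathbf G)^\circ\times\mathbf G_{\mathrm{sc}}$ of $\mathbf G$, which has a finite central kernel $A$. The fixed points on $\mathbf G_{\mathrm{sc}}$ are connected, by Steinberg's theorem. The component group of $(Z(\mathbf G)^\circ)^R$ and the group $H^1(R,A)$ are elementary abelian $p$-groups of bounded rank. The assertion follows.

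*Proof of Theorem 4.2.* We use induction on $|Q|$, starting from $m(1,G)=1$. Put $\Gamma=G\rtimes Q$ and $\mathbf C=(\mathbf G^Q)^\circ$. Let $M$ be a simple $k\Gamma$-module. It suffices to bound $m(Q,M)$.

Let $U$ be an indecomposable $p$-permutation $k\Gamma$-module with vertex $Q$. By 4.4 and Green's theorem, the projective $kC_G(Q)$-module $U(Q)$ is induced from an indecomposable projective $kC$-module. Define the *level* of $U$ to be the least $\ell(w)$ such that this $kC$-module occurs in the complex $C_w$ for $\mathbf C$. By a second induction, on $\ell$, we bound the contribution to $m(Q,M)$ of the modules of level $\ell$. We do this simultaneously for all actions of groups of order $|Q|$.

*Step 1: the variety.* Let $w$ be an element of length $\ell$ in the Weyl group of $\mathbf C$. Let $\mathbf{SU}$ be a corresponding Borel subgroup of $\mathbf C$, as in (D4). Choose a cocharacter of $\mathbf S$ in the open chamber of this Borel subgroup, with centraliser $\mathbf L=C_{\mathbf G}(\mathbf S)$. It defines a $Q$-stable parabolic subgroup $\mathbf{VL}$ with $\mathbf V^Q=\mathbf U$.

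Put $\mathbf H=[\mathbf L,\mathbf L]$. Since $(\mathbf L^Q)^\circ=\mathbf S$ is central in $\mathbf L$, the group $\mathbf H^Q$ is finite. The group $\Gamma$ acts on $\mathbf G=(\mathbf G\rtimes Q)/Q$ and preserves
$$Y=\mathcal L^{-1}(\mathbf{VH}).$$
Its subgroup $G$ acts freely. Put $\Pi=\Pi_Y$.

*Step 2: its fixed points.* Let $R\le\Gamma$ have image $R_0$ in $Q$. A point $g\in Y$ is fixed by $R$ precisely when $g^{-1}Rg=R_0$. In that case $\mathcal L(g)\in\mathbf V^{R_0}\mathbf H^{R_0}$. Conversely, any $g$ with $\mathcal L(g)\in\mathbf V^{R_0}\mathbf H^{R_0}$ is fixed by ${}^gR_0\le\Gamma$.

By 4.4, the group $\mathbf V^{R_0}\mathbf H^{R_0}$ has boundedly many components $Z$. For each of them, $G$ permutes the components of $\mathcal L^{-1}(Z)$ transitively. Thus only boundedly many conjugacy classes of subgroups $R$ have $Y^R\ne\emptyset$.

Suppose that $Y^R\cap\mathcal L^{-1}(Z)$ is non-empty. It is then a $C_G(R)$-torsor over $Z$, and it contains a point $g$ with $\mathcal L(g)\in\mathbf H^{R_0}$. Put $\mathbf C_R=C_{\mathbf G}(R)^\circ$. As a $C_G(R)$-variety, this intersection is induced from the $\mathbf C_R^F$-variety
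$$\{y\in\mathbf C_R:\mathcal L(y)\in{}^g(\mathbf V^{R_0}(\mathbf H^{R_0})^\circ)\},\tag{2}$$
via $y\mapsto yg$. Since $\mathcal L(g)$ normalises $(\mathbf L^{R_0})^\circ$ and $(\mathbf H^{R_0})^\circ$, their conjugates under $g$ are $F$-stable. So Proposition 4.3(b) applies to (2). It follows that $h(\Pi(R),S)$ is bounded for all $R$ and all simple $kC_G(R)$-modules $S$.

*Step 3: multiplicities.* We show, by downward induction on $|R|$, that $[\Pi(R):S]$ is bounded for $R\ne1$. Apply Lemma 2.6 to $\Pi(R)$ and to $C_G(R)\unlhd N_\Gamma(R)/R$.

Consider a non-projective indecomposable summand of a term of $\Pi(R)$, with vertex $R'/R$. Its Brauer quotient is a non-zero projective $kC_G(R')$-summand of a term of $\Pi(R')$. So its multiplicity is bounded, by downward induction. Only boundedly many classes of $R'$ occur. Since $|R'/R|<|Q|$, the number $m(R'/R,C_G(R))$ is bounded by the main induction, 4.4 and 2.5(c). By 2.5(b), the terms $[B^j:-]$ in Lemma 2.6 are bounded on simple modules. This proves the claim.

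In particular, every non-projective indecomposable module has bounded multiplicity in $\Pi$.

*Step 4: conclusion.* Let $\Pi(R)\neq0$ with $|R|=|Q|$, so that $\Gamma=G\rtimes R$. Then $\Pi(R)$ is a minimal complex of projective modules, and (2) is of the form (D4), with unipotent radical ${}^g\mathbf U$. The element $\mathcal L(g)\in\mathbf H^Q$ normalises both $\mathbf U$ and $F\mathbf U$. Hence the associated Weyl group element again has length $\ell$.

So $\Pi(R)$ is a sum of complexes induced from complexes $C_{w'}$ with $\ell(w')=\ell$, all with the same shift. Here we use that induction from a normal subgroup preserves minimality of complexes of projectives. By (D3), outside the degree $j_0=2\dim\mathbf U-\ell$, all summands of $\Pi$ with vertex $R$ have level less than $\ell$.

Thus each non-projective summand of $\Pi^j$ with $j\ne j_0$ has either a smaller vertex or a smaller level. The two inductions, Step 3 and 2.5(b) bound $\sum_{j\ne j_0}[B^j:M]$. By Lemma 2.6, $[\Pi:M]$ is bounded.

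Finally, take $R=Q$ and $g=1$ in (2). This shows that every $U$ with vertex $Q$ and level $\ell$ occurs in $\Pi$ for one of the boundedly many choices of $w$. ∎

**4.5.** *Making automorphisms algebraic.* Let $K=\mathbf K^F$, with $\mathbf K$ simple and simply connected. Let $\mathbf T$ be the torus of a pinning, and put $\mathbf G_0=(\mathbf K\times\mathbf T)/Z(\mathbf K)$. This group has connected centre and derived subgroup $\mathbf K$. The inner-diagonal, field and graph automorphisms of $K$ generate $\mathrm{Aut}(K)$ [GLS, §2.5], and they extend compatibly to $\mathbf G_0$.

Suppose that no exceptional isogeny is involved. A group $Q$ acting on $K$ then acts semilinearly on the $\mathbb F_q$-group $\mathbf G_0$. So it acts algebraically on the Weil restriction $\mathbf G$ of $\mathbf G_0$ to the fixed field of $Q$.

In the remaining cases $Z(\mathbf K)=1$, and $Q$ acts through $K\rtimes\langle F_0\rangle$, where $F_0^m=F$ and $m\le|Q|$. Take $\mathbf G=\mathbf K^m$, with Steinberg endomorphism $F_0$ followed by the cyclic shift. The shift is algebraic and induces $F_0^{-1}$ on $K$.

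In both cases $\mathbf G$ has connected centre, $[\mathbf G,\mathbf G]\cong\mathbf K^m$ with $m\le|Q|$, and $[\mathbf G,\mathbf G]^F=K$. By Theorem 4.2 and 2.5(a), **Theorem 3.1(a) holds when the rank of $\mathbf K$ is bounded.** The same construction bounds $m(Q,H)$ for any semisimple $\mathbf H$ of bounded rank on which $Q$ acts by inner-diagonal and field automorphisms.

## 5 Reduction to Isolated Blocks

Keep the notation of 4.5. Each simple $kG$-module belongs to a union of blocks $\mathcal E_p(G,s)$, where $s$ is a semisimple $p'$-element of the dual group [CE, Thm. 9.12]. Call a simple $kK$-module *isolated* if it lies below a module for which $C_{\mathbf G^*}(s)$ is contained in no proper Levi subgroup. This condition depends only on the series of the $kK$-module.

**Proposition 5.1.** *Theorem 3.1 for the groups $\mathbf K^F$ follows from the case of isolated modules.*

*Proof.* Suppose that $X$ is not isolated. Choose a $Q$-stable simple module $M$ over $X$, in $\mathcal E_p(G,s)$ say, and extend it to $\Gamma=G\rtimes Q$.

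*Step 1: a stable parabolic subgroup.* Let $(\mathbf T,\theta)$ be dual to $s$. Regard $\theta$ as a character of the cocharacter lattice, as in [DL, §5], and put $\Phi_\theta=\{\alpha\in\Phi:\theta(\alpha^\vee)=1\}$. Let $\mathbf L\supseteq\mathbf T$ be the Levi subgroup with roots $\Phi\cap\mathbb Q\Phi_\theta$. Let $e_L$ be the idempotent of $\mathcal E_p(L,s)$.

Since $C_{\mathbf G^*}(s)$ is connected and lies in $\mathbf L^*$, the pair $(\mathbf L,e_L)$ is determined by the series up to $G$-conjugacy, and its stabiliser in $G$ is $L$. Its stabiliser $N$ in $\Gamma$ therefore satisfies $\Gamma=GN$ and $N\cap G=L$.

We claim that $\mathbf L$ is the centraliser of the torus $(Z(\mathbf L)^N)^\circ$. Let $\Omega$ be a Sylow $p$-subgroup of the stabiliser of $\theta$ in $N_{\mathbf LN}(\mathbf T)/\mathbf T$. It maps onto $N/L$. We must show that
$$\sum_{\omega\in\Omega}\omega\alpha^\vee\in\mathbb Q\Phi_\theta^\vee\quad\Longrightarrow\quad\alpha\in\mathbb Q\Phi_\theta .$$

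If $\Phi_\theta$ is a Levi subsystem, then the sum lies in $\mathbb Z\Phi_\theta^\vee$. So $\theta(\alpha^\vee)^{|\Omega|}=1$, and $\alpha\in\Phi_\theta$ because $\theta$ has $p'$-order.

Next suppose that the Dynkin diagram of $\mathbf K$ has no symmetry of order $p$. Let $\Phi_0$ be the irreducible component containing $\alpha$. Its stabiliser $\Omega_0\le\Omega$ acts on $\Phi_0$ through the Weyl group. Centralisers of semisimple $p'$-elements have component groups of $p'$-order, so $\Omega_0$ even acts through the Weyl group of $\Phi_0\cap\Phi_\theta$. Hence $\omega\alpha^\vee\equiv\alpha^\vee$ modulo $\mathbb Q\Phi_\theta^\vee$ for $\omega\in\Omega_0$. Projecting the sum to $\mathbb Q\Phi_0^\vee$ gives the claim.

These two cases are exhaustive. For $p=2$ in types $A$, $D$, $E_6$, and for $p=3$ in type $D_4$, the only centralisers of semisimple $p'$-elements that are not Levi subgroups are $A_2^3\subset E_6$ and $A_1^4\subset D_4$. Both are isolated.

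A generic cocharacter of $(Z(\mathbf L)^N)^\circ$ now defines an $N$-stable parabolic subgroup $\mathbf{VL}$.

*Step 2: the bimodule.* Let
$$Y=\{g\mathbf V\in(\mathbf G\rtimes Q)/\mathbf V:\mathcal L(g)\in\mathbf V\cdot F\mathbf V\},$$
with its action of $\Gamma\times N$. Put $\Pi=\Pi_Ye_L$, and let $P$ be a Sylow $p$-subgroup of $N$. We apply the following results to the disconnected group $\mathbf G\rtimes Q$.

- Every $p$-subgroup with a fixed point on $Y$ is conjugate to $\Delta R$ for some $R\le P$. The variety $Y^{\Delta R}$ is the corresponding variety for the centraliser of $R$ and for $\mathbf V^R$ [BDR, §3.A].
- The Brauer image $\mathrm{br}_R(e_L)$ is a sum of idempotents of $(C_{\mathbf G}(R)^\circ,C_{\mathbf L}(R)^\circ)$-regular series [BDR, Prop. 4.11, Thm. 4.14].
- For regular series, the cohomology is concentrated in the middle degree. For $(\mathbf L,e_L)$ it induces a Morita equivalence between $\mathcal E_p(L,s)$ and $\mathcal E_p(G,s)$ [BR1, §11].

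So the cohomology of $\Pi(\Delta R)$ is concentrated in degree
$$d(R)=\dim\bigl(\mathrm{Lie}\,\mathbf V/\mathrm{Lie}(\mathbf V\cap F\mathbf V)\bigr)^R.$$

Let $H=H^{d(1)}(\Pi)$ and $E=H|_{\Delta P}$. By $(*)$, the complex $\Pi\otimes_k\Pi^*$ is homotopy equivalent to $H\otimes_kH^*$. This is therefore a relatively $\Delta P$-projective $p$-permutation module. In particular $E$ is endo-permutation. As $H\mid H\otimes H^*\otimes H$, we also get $H\mid\mathrm{Ind}_{\Delta P}^{\Gamma\times N}E$.

Since $r\nmid|P|$, there is a complex representation $\rho$ of $P$ with $d(R)=\dim\rho^R$ for all $R$. Let $\Sigma$ be the reduced simplicial chain complex of its one-point compactification. Every Brauer quotient of the $kP$-complex $\Pi\otimes\Pi\otimes\Sigma$ has its cohomology in degree $0$. By $(*)$, $E\otimes E$ is a permutation module. Thus every restriction of $E$ is torsion.

*Step 3: transfer.* The Morita correspondent $M'$ of $M$ is $N$-stable, so it extends uniquely to $N$. By uniqueness of extensions, $M\cong H\otimes_NM'$ and $M'\cong H^*\otimes_\Gamma M$. Hence
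$$M\mid\mathrm{Ind}_P^\Gamma(E\otimes M'),\qquad M'\mid\mathrm{Ind}_P^N(E^*\otimes M).$$

Consider a cap of $M_Q$. By the first relation and the Mackey formula, after conjugating we have $Q\le P$, and the cap is a summand of $E\otimes M'_Q$. Put $L'=[\mathbf L,\mathbf L]^F$. By Lemma 2.3, each cap of $X_Q$ is then a summand of $E'\otimes X'_Q$. Here $E'$ is torsion and $X'$ is a $Q$-stable simple constituent of $M'|_{L'}$.

Restrict the second relation to $L'\le K$. This shows that a vertex of $X'$ lies in a $\Gamma$-conjugate of a vertex of $X$. Since $L'\cap O_p(Z(K))\le Z(L')$, we get $v(X')\le v(X)$.

Finally, $L'$ is a direct product of simply connected groups of Lie type, permuted by $Q$. The factors of $X'$ are isolated, since $s$ is isolated in $\mathbf L^*$. Remark 3.2 gives both parts of Theorem 3.1 for $X$. ∎

## 6 Isolated Blocks

Let $X$ be isolated. From now on $\mathbf G$ is the group $\mathbf G_0$ of 4.5. Let $M$ be a simple module over $X$, in $\mathcal E_p(G,s)$, and put $\mathbf C=C_{\mathbf G^*}(s)$. A sign $\epsilon=\pm1$ distinguishes untwisted from twisted types.

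**6.1.** *Proof of Theorem 3.1(b).* By Lemma 3.3(b), we may assume that $\mathrm{Out}(K)$ has non-cyclic Sylow $p$-subgroups. Then one of the following holds:

1. $K$ has type $A^\epsilon$ with $p\mid q-\epsilon$, or $K$ is classical and $p=2$.
2. $p=3$ and $K=D_4(q)$, or $p=3$ and $K=E_6^\epsilon(q)$ with $3\mid q-\epsilon$.
3. $p=2$ and $K=E_6(q)$ or $E_7(q)$.

In case 1, $s$ is central and $X$ lies in the principal block; see [FS] and [CE, Thm. 21.14]. So $v(X)>1$.

In cases 2 and 3, suppose that $v(X)=1$. The block of $M$ contains some $\chi\in\mathcal E(G,s)$, and $|K:Z(K)|_p$ divides $\chi(1)$. The unipotent Jordan correspondent $\lambda$ of $\chi$ therefore satisfies
$$|[\mathbf C,\mathbf C]^F|_p/\lambda(1)_p\le|Z(K)|_p.$$
If $s$ is not central, then in the four cases listed $\mathbf C$ has type $A_1^4$, $A_5^\epsilon A_1$, $A_2^3$, $A_5A_2$, respectively. By the hook formula, the left side is at least $3$, $3^5$, $4$, $4$. The right side is $1$, $3$, $1$, $2$. So $s$ is central, and $X$ is the reduction of a unipotent character.

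In these types a non-real unipotent character has character field $\mathbb Q(\zeta_3)$, apart from the two cuspidal characters of $E_7(q)$; see [GM, §4.5]. The degree polynomial of those two is prime to $q+1$, so they do not occur here. A Brauer character with values in $\mathbb Q(\zeta_3)$ is rational if $p=3$. If $p=2$, its Frobenius twist is its dual. Lemma 3.3(b) completes the proof. ∎

**6.2.** *The setting for Theorem 3.1(a).* From now on, *bounded* means bounded in terms of $c$. By 4.5, we may assume that $K$ is classical of large rank. In case 1 above, Lemma 3.3(a) bounds the rank. So $p$ is odd, and $p\nmid q-\epsilon$ in type $A^\epsilon$.

After conjugation, we may assume that $Q\le K\rtimes\langle\sigma\rangle$ and that $Q$ maps onto $\langle\sigma\rangle$. Here $\sigma$ is induced by a Frobenius endomorphism $F_0$ with $F_0^m=F$, and $m=|\sigma|$ is odd. By Lemma 2.3(b), we may take $M$ to be a module for $G\rtimes\langle\sigma\rangle$, and it suffices to bound the caps of $M|_Q$. The class of $s$ is $F_0$-stable and $\mathbf C$ is connected, so we may take $s$ to be $F_0$-fixed.

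In type $A$ the element $s$ is central, and $C$ has one *factor*, of type $A^\epsilon$. Otherwise $C$ has one or two factors of type $B$, $C$ or $D$ over $\mathbb F_q$, or one over $\mathbb F_{q^2}$. Put $q_1=q^2$ for unitary groups and for factors over $\mathbb F_{q^2}$, and $q_1=q$ otherwise. Let $e$ be the order of $q_1$ modulo $p$.

The unipotent characters $\lambda_\Lambda$ of a factor are labelled by $\beta$-sets or symbols, up to shift. We view a label $\Lambda$ as a set of *beads* containing all very negative positions and no very positive ones. The other positions are *gaps*. Define permutations $\tau$ and $\eta$ of the positions as follows.

| type | positions | $\tau$ | $\eta$ |
|---|---|---|---|
| $A^+$ | $\mathbb Z$ | $x\mapsto x+1$ | $\tau^e$ |
| $A^-$ | $\mathbb Z$ | $x\mapsto x+2$ | $x\mapsto x+e'$, with $e'$ the order of $-q$ mod $p$ |
| $B,C,D$ | $\mathbb Z\times\mathbb Z/2$ | $(x,y)\mapsto(x+1,y)$ | $\tau^e$ for odd $e$, and $\tau^{e/2}\iota$ for even $e$ |

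In the last line $\iota$ interchanges the two rows, and $\lambda_\Lambda=\lambda_{\iota\Lambda}$. If $\Lambda=\iota\Lambda$ has positive rank, then $\lambda_\Lambda$ is the sum of two irreducible characters, interchanged by the graph automorphism.

The orbits of $\eta$ are the *runners*. Sliding all beads down their runners takes $w$ moves and produces the *core* $\kappa$; we call $w$ the *weight*. We are in the *linear case* if $\eta=\tau^e$. Otherwise we are in the *unitary case*: then $\eta^2=\tau^e$, and $\tau$ permutes the $e\ge2$ runners cyclically.

**6.3.** *Steps.* A *step of size $a$* replaces one factor by its split Levi subgroup $\mathrm{GL}_a(q_1)\times(\text{a smaller factor of the same type})$. Since $m$ is odd, this Levi subgroup can be taken to be the centraliser of an $F_0$-split torus of rank one. Centralise these tori in $\mathbf G^*$ and dualise. A sequence of $t$ steps then gives $F_0$-stable standard Levi subgroups $\mathbf G=\mathbf L_0>\dots>\mathbf L_t$.

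Each step splits off a group $\mathrm{GL}_a(q_1)$ from the classical component, or $\mathrm{GL}_{2a}(q)$ for a factor of type $B$, $C$ or $D$ over $\mathbb F_{q^2}$. Let $G_A$ be the product of these groups, and $K_A$ the product of the corresponding special linear groups. Write $[\mathbf L_t,\mathbf L_t]^F=K_A\times K_t$. Then
$$|G|=|Z(G)|\,|K|,\qquad |L_t|=|Z(G)|\,|G_A|\,|K_t|.$$

We use the following facts about the groups $L=L_j$, all of which have connected centre.

**(J1)** Jordan decomposition labels $\mathcal E(L,s)$ by the unipotent characters of $C_{\mathbf L^*}(s)^F$. It commutes with Harish-Chandra restriction followed by projection to the series [GM, §4.7], and $\sigma$ preserves the labels [CS]. Every simple module in $\mathcal E_p(L,s)$ occurs in the reduction of a member of $\mathcal E(L,s)$ [CE, Thm. 14.4]. Restriction to $[\mathbf L,\mathbf L]^F$ is multiplicity-free [CE, Ch. 15]. It is irreducible if $s$ is central, and has at most $|Z([\mathbf L,\mathbf L])|$ constituents in general.

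**(J2)** Two members of $\mathcal E(L,s)$ lie in the same block precisely when their labels have the same core on each factor, up to $\iota$, and agree on factors of weight $0$. A defect group of the block of $X$ has $p$-rank at least each weight [FS, CE1, En]. So the weights are bounded, by Lemma 3.3(a).

**(J3)** For a label $\lambda$, let $\delta(\lambda)$ be the $p$-part of the product of the orders of the factors, divided by $\lambda(1)_p$. By the hook formula [Ol],
$$\delta(\lambda)=\prod(q_1^{ej}-1)_p,$$
taken over all pairs consisting of a bead $x$ and a gap $\eta^{-j}x$ with $j>0$.

**(J4)** Harish-Chandra restriction of unipotent characters is given by restriction in the relative Weyl groups [GM, §3.2]. In particular, in a step of size $a$, the Steinberg character of $\mathrm{GL}_a(q_1)$ occurs with $\sum\lambda_{\Lambda'}$. Here $\Lambda'$ runs through the bead sets obtained from $\Lambda$ by applying $\tau^{-1}$ to $a$ distinct beads.

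Let $\chi\in\mathcal E(G,s)$ have label $\lambda$. Let $\chi_t\in\mathcal E(L_t,s)$ have label $\mu\boxtimes\lambda_t$, where $\mu$ belongs to the split-off factors. Let $\xi$ be the character of $G_A$ with label $\mu$. Then $\chi_t|_{K_A}$ is a multiple of $\xi|_{K_A}$, and the degree formula for Jordan decomposition gives
$$\chi(1)_p=|K|_p/\delta(\lambda),\qquad\chi_t(1)_p=\xi(1)_p\,|K_t|_p/\delta(\lambda_t).\tag{3}$$

Let $e_j$ be the averaging idempotent of the finite unipotent radical for $\mathbf L_j<\mathbf L_{j-1}$. Let $c_j$ be the sum of the blocks in $\mathcal E_p(L_j,s)$ with prescribed cores on the remaining classical factors. Then
$$\varepsilon_0=e_1c_1\cdots e_tc_t\in\mathcal OG$$
is an idempotent fixed by $L_t\langle\sigma\rangle$.

The next lemma uses a scalar familiar from [Br2].

**Lemma 6.4.** *Let $J\le G$ be $\sigma$-stable, and let $\varepsilon\in\mathcal OG$ be an idempotent fixed by $J\langle\sigma\rangle$. Suppose that $|G:J|\chi(\varepsilon)/\chi(1)$ is a unit for some irreducible character $\chi$ in the block of $M$. Then each cap of $M|_Q$ is conjugate to a cap of $(\varepsilon M)|_R$, for some conjugate $R\le J\langle\sigma\rangle$ of $Q$.*

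*Proof.* The given scalar is the value of the central character of $\chi$ on $z=\sum_{g\in G/J}g\varepsilon g^{-1}$. So $z$ acts invertibly on $M$. Its action factors through $\mathrm{Ind}_{J\langle\sigma\rangle}^{G\langle\sigma\rangle}(\varepsilon M)$, via $x\mapsto\sum g\otimes\varepsilon g^{-1}x$. Thus $M$ is a summand of this induced module, and the Mackey formula applies. ∎

**6.5.** *The linear case.* On each factor of positive weight $w$, take one step of size $ew$ and prescribe the same core. Put $J=L_t$ and $\varepsilon=\varepsilon_0$. The remaining classical factors have weight $0$, and $G_A$ has bounded rank.

Choose $\chi$ by applying $\eta^w$ to a highest bead of each core. It lies in the block of $M$, by (J2). Its label differs from the core by a single row of the diagram. So the character of $J$ obtained by applying $\varepsilon$ to $\chi$ is a sum of $1$, $2$ or $4$ characters $\chi_t$ of equal degree, with $\mu$ trivial. Moreover
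$$\delta(\lambda)=\prod_{\text{factors}}\ \prod_{j=1}^w(q_1^{ej}-1)_p=\prod_{\text{factors}}|\mathrm{GL}_{ew}(q_1)|_p=|G_A|_p/\xi(1)_p .$$
By (3), Lemma 6.4 applies.

Now let $\chi\in\mathcal E(G,s)$ be any character in the block. The steps have bounded size, so by (J4) and (J1) the character $\varepsilon\chi$ has boundedly many constituents on $K_A\times K_t$. Their $K_t$-components have defect zero. By (J1) and Proposition 4.3(a), $\varepsilon M$ has bounded length over $K_A\times K_t$.

A cap of $(\varepsilon M)|_R$ comes from an $R$-stable homogeneous component $X'\otimes Y$ for $K_t$. Here $X'$ is simple and projective, and $Y$ is a $k[K_A\rtimes R]$-module of bounded length over $K_A$. The group $K_t$ has large rank and $\mathrm{Out}(K_t)$ has cyclic Sylow $p$-subgroups. So $X'_R$ is torsion, by Lemma 3.3(b). The caps of $Y|_R$ are bounded by 2.5(a) and 4.5. Hence the caps of $M|_Q$ are bounded.

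**6.6.** *The unitary case.* Consider one factor, with core $\kappa$ and weight $w$. Number the runners by $\mathbb Z/e$, so that $\tau$ maps runner $i-1$ to runner $i$. Let $g_i$ be the lowest gap of $\kappa$ on runner $i$, and define $a_i$ by $g_i=\eta^{a_i}\tau g_{i-1}$. Then $\sum a_i=-2$. If all $a_i\le2w+10$, the core therefore has bounded rank.

Suppose instead that $a=a_i>2w+10$. In types $B$, $C$, $D$ write $e=2d$, so that $\iota$ adds $d$ to the number of a runner. For a label $\Lambda$ with core $\kappa$, define $\Lambda^\dagger$ as follows.

- If $\kappa\ne\iota\kappa$, or in type $A^-$, interchange the runners $i-1$ and $i$ via $\tau$. Take a step of size $a$.
- If $\kappa=\iota\kappa$, then $d\ge2$, since otherwise $a_0=a_1=-1$. Interchange the runners $i-1$ and $i$, and also $i+d-1$ and $i+d$. Take a step of size $2a$.

In either case prescribe the core $\kappa^\dagger$. The label $\Lambda^\dagger$ has weight $w$, and it has the same value of $\delta$ as $\Lambda$.

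*Claim.* The only $\Lambda'$ in (J4) with core $\kappa^\dagger$ or $\iota\kappa^\dagger$ is $\Lambda^\dagger$.

Since $a\ge w$, the map $\tau$ sends every bead of $\Lambda$ on runner $i-1$ to a bead. So exactly $a$ beads on runner $i$ have a gap as their preimage under $\tau$. Let $n_j$ be the number of beads moved from runner $j$ in forming $\Lambda'$.

If $\Lambda'$ has core $\kappa^\dagger$, then counting beads on the runners determines the $n_j$ up to a common additive constant. Their sum is the size of the step. So they are the same as for $\Lambda^\dagger$, and $\Lambda'=\Lambda^\dagger$.

It remains to exclude the core $\iota\kappa^\dagger\ne\kappa^\dagger$ when $\kappa\ne\iota\kappa$. Counting beads on the pairs of runners $\{j,j+d\}$ gives $n_j=0$ for $j\ne i,i+d$. Put $n=n_i$, so that $n_{i+d}=a-n$.

Let $d\ge2$. Moving $n$ beads from runner $i$ to runner $i-1$ raises the weight on these two runners by $n(a-n)$. As $\Lambda'$ has weight $w$, this forces $n=a$ or $n=0$. The first gives core $\kappa^\dagger$, and the second gives $\kappa=\iota\kappa$. Both are excluded.

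Let $d=1$. Suppose that a bead $x$ on runner $i-1$ is moved. Then $\tau^{-j}x$ is a gap for some $j>0$. If this gap is on runner $i$, then $\tau^{-j-1}x$ is a gap too. So $x$ lies above a gap on its own runner, and at most $w$ beads do so. Thus $a-n\le w$. The parameter $a_i$ of the core of $\Lambda'$ is then $3a-4n\le4w-a$. That of $\iota\kappa^\dagger$ is $a-2$, which is larger. This proves the claim.

Repeat such steps on both factors until all $a_i\le2w+10$. Then $K_t$ has bounded rank. Let $\psi$ be a $\sigma$-stable non-degenerate linear character of the standard maximal unipotent subgroup of $K_A$, and let $e_\psi$ be its idempotent. Put
$$\varepsilon=\varepsilon_0e_\psi,\qquad J=O_p(Z(G))\times K_t .$$

By the theory of Gelfand–Graev characters, $\xi(e_\psi)=1$ if $\mu$ is the Steinberg character, and $\xi(e_\psi)=0$ otherwise. So only the terms described in (J4) contribute to $\varepsilon\chi$. By the claim, each step sends $\lambda_\Lambda$ to $\lambda_{\Lambda^\dagger}$ with multiplicity one. If $\Lambda=\iota\Lambda$, each of its two halves is sent to one half of $\lambda_{\Lambda^\dagger}$, by symmetry under the graph automorphism.

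Hence, for every $\chi\in\mathcal E(G,s)$ in the block, $\varepsilon\chi$ is the sum of $e_\psi\chi_t$ over $1$, $2$ or $4$ characters $\chi_t$ of equal degree. These satisfy $\delta(\lambda_t)=\delta(\lambda)$ and $\chi_t(e_\psi)=\chi_t(1)/\xi(1)$. By (3),
$$\chi(\varepsilon)_p=|K_t|_p/\delta(\lambda).$$
Since $|G:J|_p=|K:K_t|_p$, Lemma 6.4 applies.

Exactly one constituent of $\xi|_{K_A}$ contains $\psi$, and it does so once. So by (J1), $e_\psi\chi_t$ is a multiplicity-free sum of $L_t$-conjugate characters of $K_t$. There are at most $|Z(\mathbf K_t)|$ of these. By (J1) and Proposition 4.3(a), $\varepsilon M$ has bounded length over $K_t$. Its caps on $R$ are bounded by 2.5(a) and 4.5.

This completes the proof of Theorem 3.1, and hence of Theorem A. ∎

## 7 Vertices and Defect Groups

*Proof of Theorem B.* Let $\theta$ be a character of $\mathbb F_{q^p}^\times$ of order $p^{a+1}$. As $\theta^q\ne\theta$ and $p$ is prime, $\theta$ defines a cuspidal character of $\mathrm{GL}_p(q)$. This character lies in the principal block [FS].

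Its restriction to the mirabolic subgroup is irreducible and is induced from the unitriangular group, so it has defect zero. Hence its reduction $M$ is simple, and is projective over the mirabolic subgroup. The centre acts trivially on $M$, because $\theta$ has $p$-power order. Thus $M$ is a simple module in the principal block of $\mathrm{PGL}_p(q)$.

A Sylow $p$-subgroup of $\mathrm{PGL}_p(q)$ is $P=A\rtimes C_p$, where $A$ is the $p$-part of the diagonal torus. The group $A$ lies in the image of the mirabolic subgroup, so $M|_A$ is free. The centre $Z=Z(P)\le A$ has order $p$. Each $y\in P\setminus A$ has order $p$ and centraliser $\langle y\rangle\times Z$.

Let $\mathcal E$ be the set of these centralisers. Every elementary abelian subgroup of $P$ lies in $A$ or in a member of $\mathcal E$. Distinct members of $\mathcal E$ meet in $Z$.

We now argue as in [Be]. Let $E\in\mathcal E$. The variety of $M|_E$ does not contain the line belonging to $Z$, so it is a finite union of other lines. By Carlson's theorem, $M|_E$ is stably a direct sum of modules supported on the individual lines. The group $N_P(E)/E$ acts faithfully on $E$ by transvections fixing $Z$, so it permutes these lines freely. Let $M_E$ be the sum of the summands belonging to one line from each orbit.

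Summing over representatives of the $P$-classes in $\mathcal E$, we obtain a natural map
$$\bigoplus_E\mathrm{Ind}_E^PM_E\longrightarrow M|_P .$$
Both sides are free over $A$. By the Mackey formula, the map is a stable isomorphism on each member of $\mathcal E$. By Chouinard's theorem, it is a stable isomorphism of $kP$-modules.

So a vertex of $M$ lies in a group $C_p\times C_p$. It is not cyclic, by Erdmann's theorem [Er], because $P$ is not cyclic. ∎

By Dirichlet's theorem, $a$ can be arbitrarily large. So Puig's question has a negative answer for every odd prime.
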